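# Chaos in finite random neural networks over polynomial times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the noiseless random network of Sompolinsky, Crisanti and Sommers with $N$ neurons and gain $g>1$. Mean-field limit theorems for such networks hold on fixed time intervals, and comparison of trajectories cannot go beyond times of order $\log N$. We prove that the finite network obeys the mean-field equation, and remains chaotic, over polynomial times. Up to time $N^\alpha$, for any $\alpha<1/4$, its activity stays bounded below and its autocorrelation decays exponentially in the time lag, up to a vanishing error. On a shorter polynomial horizon, it has polynomially many positive Lyapunov exponents. The proof couples the neurons to independent Gaussian families indexed by a continuous label. It then shows that decay of correlations survives small errors in the mean-field equation, whatever the length of the time interval.

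## Introduction

Cortical activity is irregular even under constant stimulation. Sompolinsky, Crisanti and Sommers [13] proposed that a deterministic network can generate this irregularity by itself. For firing-rate neurons with independent Gaussian weights, they predicted that above a critical gain the autocorrelation decays to zero and the largest Lyapunov exponent is positive. Their calculation, detailed in [8], lets the network size tend to infinity, assumes stationarity, and selects one of a continuum of stationary solutions by a stability argument. The Lyapunov spectrum has since been studied numerically [10] and derived at large $N$ by methods of statistical physics [7].

The mathematical theory started with Ben Arous and Guionnet [2] and was extended to neural networks with populations, space and delays in [4, 5]. See [6] for noiseless flows with random data. These theorems fix the time interval before letting $N$ grow. The restriction is serious in the chaotic phase, where an error of size $N^{-1/2}$ becomes macroscopic in a time of order $\log N$. They leave open the possibility that the network settles on an equilibrium or a cycle soon afterwards. This gap between the limit equation and the finite network was stressed in [12], and the recent finite-time theory of [17] leaves accuracy uniform in time as a separate question. To our knowledge, no published result shows that a typical trajectory of the noiseless network is still chaotic on any polynomial time scale.

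We prove this for every gain above the threshold. We do not reach infinite time at fixed $N$, and we do not prove that the mean-field solution becomes stationary.

Our coupling resembles the one in Touboul's treatment of neural fields [15], which builds on the coupling method of [14]. There, each neuron carries a whole family of mean-field processes, indexed by a continuous label, and is compared with the member that has its own label and its own noise. Here the noise of neuron $i$ is a Gaussian vector $G_i$ extracted from its synaptic weights, and its family is $(w\cdot G_i)_{w\in\mathbb R^d}$. The label $w$ moves in time and may depend on the entire network. Since the law of large numbers holds uniformly in the label, we never need to predict it, and the instability of trajectories does not enter the averaging error.

The extraction of $G_i$ uses the conditioning technique of [1, 3]. Its combination with uniform concentration, over polynomially many steps, was used for message passing algorithms by Li and Wei [11].

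The coupling yields an approximate solution of the mean-field equation on a very long interval. The main work is to show that the errors cannot drive it towards the frozen or oscillating solutions of that equation.

Section 1 states the results and Section 2 analyzes the mean-field equation. Section 3 constructs the coupling and proves the decay of correlations. Section 4 treats the Lyapunov exponents, and Section 5 discusses what remains open.

## 1. Mathematical setting

On $\mathbb R^N$ we use $\langle u,v\rangle=N^{-1}\sum_i u_iv_i$ and $|u|=\langle u,u\rangle^{1/2}$. Scalar functions act coordinatewise. The network is

$$\dot x_t=-x_t+gJ\phi(x_t),\qquad x_0=\xi, \tag{1}$$

under the following assumptions.

- **(H1)** $g>1$. The $J_{ij}\sim\mathcal N(0,1/N)$ and $\xi_i\sim\mathcal N(0,q_0)$, with $q_0>0$, are all independent.
- **(H2)** $\phi(x)=\int_0^\infty\omega^{-1}\sin(\omega x)\,\mu(d\omega)$ for a probability measure $\mu$ on $(0,\infty)$.
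- **(H3)** $\phi$ has a bounded holomorphic extension to a strip $|\operatorname{Im}z|<h_0$.

The standard choice $\phi=\tanh$ corresponds to $\mu(d\omega)=\omega\,d\omega/\sinh(\pi\omega/2)$. Normalized arctangent and error functions are also covered.

The letters $A,c$ denote positive constants that may change from line to line. Unless stated otherwise, they depend only on $(g,\phi,q_0)$. The event $\Omega_N=\{\|J\|\le3,\ |\xi|^2\le2q_0\}$ has probability tending to one [16]. On it,
$$|x_t|^2\le\bar q:=\max(2q_0,\,9g^2\|\phi\|_\infty^2)\quad\text{for all }t.$$

If $(X,X')$ is centered Gaussian with variances $q,q'$ and covariance $z$, then (H2) gives

$$F(z):=\mathbb E[\phi(X)\phi(X')]=\sum_{n\text{ odd}}\frac{b_n(q)b_n(q')}{n!}z^n,\qquad b_n(q)=\int\omega^{n-1}e^{-\omega^2q/2}\mu(d\omega)>0 .$$

For $|z|\le\sqrt{qq'}$ we have $F'(z)=\mathbb E[\phi'(X)\phi'(X')]\in(0,1]$ and $|F''|\le\Lambda:=\|\phi''\|_\infty^2$.

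Let $I=[t_-,t_+]$, or $I=(-\infty,t_+]$, in which case we set $t_-=-\infty$. A *kernel* is a bounded measurable function on $I^2$, extended by zero. We write $Y\succeq0$ if $Y$ is symmetric and positive semidefinite. Define

$$\mathcal TY(t,s)=g^2\int_{-\infty}^t\int_{-\infty}^se^{-(t-u)-(s-v)}Y(u,v)\,dv\,du,\qquad E_\sigma(t,s)=e^{-(t-\sigma)-(s-\sigma)}\mathbf 1_{t,s\ge\sigma},$$

with $E_{-\infty}=0$. Given $C\succeq0$ with diagonal $q_t=C(t,t)\le\bar q$, set

$$a_n(t,s)=\frac{b_n(q_t)b_n(q_s)}{n!},\qquad F(Y)=\sum_{n\text{ odd}}a_nY^n,\qquad D=\sum_{n\text{ odd}}na_nC^{n-1}.$$

Products of kernels are pointwise. The coefficients $a_n$ are always those of $C$, even when $Y\ne C$. There is a constant $b>0$ with $a_1,a_3\ge b$.

A *solution* is a kernel $C\succeq0$, bounded by $\bar q$, that satisfies the mean-field equation

$$C=q_0E_{t_-}+\mathcal TF(C). \tag{2}$$

Our first result concerns the empirical autocorrelation $C^N(t,s)=\langle x_t,x_s\rangle$.

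**Theorem 1.** *There are $\underline q,A_*,c_*>0$, depending only on $(g,\phi,q_0)$, with the following property. Let $\alpha<1/4$ and $\varepsilon>0$, and let $H:\mathbb R^n\to\mathbb R$ be bounded with bounded first and second derivatives. With probability tending to one, the following hold simultaneously for all times in $[0,N^\alpha]$.*

*(i) $|C^N-q_0E_0-\mathcal TF(C^N)|\le\varepsilon$. Moreover, $N^{-1}\sum_iH(x^i_{t_1},\dots,x^i_{t_n})$ is within $\varepsilon$ of the integral of $H$ against the centered Gaussian law with covariance $(C^N(t_j,t_l))_{j,l}$.*

*(ii) $C^N(t,t)\ge\underline q$ and*
$$-\varepsilon\le C^N(t,s)\le A_*e^{-c_*|t-s|}+\varepsilon .$$

In particular, $|x_t-x_s|^2\ge\underline q$ whenever $|t-s|$ exceeds a constant independent of $N$. On this horizon the trajectory approaches no equilibrium and never returns close to a distant past state.

Let $M_t=\partial x_t/\partial\xi$. Then $y_t=M_ty_0$ solves $\dot y=-y+gJ(\phi'(x)y)$.

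**Theorem 2.** *There are $c,\gamma>0$, depending only on $(g,\phi,q_0)$, with the following property. Let $0<\alpha<1/20$ and $\beta<1/2-6\alpha$. With probability tending to one, there is a subspace $\mathcal V\subset\mathbb R^N$ of dimension at least $N^\beta$ such that*
$$|M_ty|\ge c\,e^{\gamma(t-s)}|M_sy|\qquad\text{for all }y\in\mathcal V\text{ and }0\le s\le t\le N^\alpha .$$

Thus at least $N^\beta$ of the Lyapunov exponents measured over time $N^\alpha$ exceed $\gamma-o(1)$.

## 2. Analysis of the mean-field equation

### 2.1. Linear equations with positive kernels

We call $Y$ *positive* if both $Y\succeq0$ and $Y\ge0$. Products of positive kernels are positive by Schur's theorem. A *multiplier* is a positive kernel $B\le1$. For example, $a_1$ and $D$ are multipliers.

Put $\mathcal T_BY=\mathcal T(BY)$. For a multiplier $B$, this operator preserves both orders $\succeq$ and $\ge$. On kernels supported in a bounded square, the Volterra series $\mathcal G_B=\sum_{k\ge0}\mathcal T_B^k$ converges and inverts $1-\mathcal T_B$. We use four elementary facts.

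*Harnack inequality.* Let $\mathcal H$ be the class of kernels $\lambda E_\sigma+\mathcal TR$ with $\lambda\ge0$ and $R\ge0$. For $Y\in\mathcal H$,

$$Y(t,s)\ge e^{-(t-u)-(s-v)}Y(u,v)\qquad(t\ge u,\ s\ge v). \tag{3}$$

*Gronwall inequality.* Let $P_\sigma=(-\infty,\sigma]^2$. Applying Gronwall's lemma to $t\mapsto\sup_{P_t}|Y|$ gives

$$|Y|\le\varepsilon+\mathcal T(|Y|\mathbf 1_{P_\sigma^c})\quad\Longrightarrow\quad|Y(t,s)|\le\varepsilon\, e^{2g^2(t\vee s-\sigma)_+}. \tag{4}$$

*Finite memory.* The operator $\mathcal T$ maps $e^{-u/2}$ to at most $2g^2e^{-t/2}$. Fix an integer $L$ with $2g^2e^{-L/2}\le e^{-1}$, and let $W=[t-Lk,t]^2$. Then

$$\mathcal T^k\mathbf 1_{W^c}(t,t)\le2e^{-k},\qquad\text{and}\qquad\sum_{j<k}\mathcal T^jE_{t_-}(t,t)\le e^{-k}\ \text{ if }t\ge t_-+Lk. \tag{5}$$

*Mass near the diagonal.* Let $\chi=\mathbf 1_{|u-v|\le1}$. For a multiplier $B$, define
$$m_k^B(t)=\mathcal T_B^k1(t,t),\qquad \nu_k^B(t)=\mathcal T_B^k(\chi\mathbf 1_W)(t,t).$$
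Cut $[t-Lk,t]$ into unit intervals $I_j$. By Cauchy–Schwarz, $\mathbf 1_W\preceq Lk\sum_j\mathbf 1_{I_j^2}$. With (5), this gives

$$m_k^B(t)\le Lk\,\nu_k^B(t)+2e^{-k}. \tag{6}$$

Note that $\nu_k^B(t)$ depends only on the values of $B$ in $W$. We say that $B$ is *$k$-expanding at $t$* if $\nu_k^B(t)\ge2e^3$.

The first proposition turns a summability bound into exponential decay, as in Datko's theorem [9].

**Proposition 3.** *For each $\kappa>0$ there are $\eta,A_1,\gamma_1>0$, independent of $I$, such that the following holds. Let $B$ be a multiplier, and suppose some kernel $Y$ satisfies*
$$-\eta\le Y\le\bar q,\qquad Y\ge\mathcal T_BY+\mathcal T(\kappa\chi-\eta).$$
*Then $\mathcal T_B^k1\le A_1e^{-\gamma_1k}$ for all $k$.*

*Proof.* Iterating $n$ times and using $B\le1$, we get
$$\bar q\ge\kappa\sum_{k=1}^n\nu_k^B(t)-\eta(n+1)g^{2n}.$$
Choose $n$ with $\kappa\sum_{k=1}^n(\frac12-2e^{-k})/(Lk)>\bar q+1$, and then set $\eta=g^{-2n}/(n+1)$. By (6), for each $t$ there is $k\in\{1,\dots,n\}$ with $m_k^B(t)\le\frac12$.

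Let $\bar m_j=\sup\mathcal T_B^j1$. This supremum can be taken on the diagonal, since $\mathcal T_B^j1\succeq0$. For $j\ge n$ we have $m_j^B(t)\le m_k^B(t)\,\bar m_{j-k}$, and hence $\bar m_j\le\frac12\max_{1\le k\le n}\bar m_{j-k}$. It follows that $\bar m_j\le g^{2n}2^{-\lfloor j/n\rfloor}$. ∎

**Proposition 4.** *Let $B$ be a multiplier and let $Y\in\mathcal H$ satisfy $Y\ge\mathcal T_BY$. Put $y(t)=Y(t,t)$ and $M=Lk+1$. Let $\rho\in(0,\infty]$ and let $s\le t$ be in $I$. Suppose that $B$ is $k$-expanding at every $u\in(s+M,t]$ for which $y(u)<\rho$. Then*

$$y(t)\ge e^{-2M}\min\big(\rho,\ 2^{(t-s)/M-1}y(s)\big). \tag{7}$$

*Proof.* For $t\le s+M$, this follows from (3). Let $t>s+M$. There is nothing to prove if $y(t)\ge\rho$. Otherwise, (3) gives $Y(u,v)\ge e^{-3}y(u\wedge v-1)$ for $|u-v|\le1$, so
$$y(t)\ge\mathcal T_B^k(Y\chi\mathbf 1_W)(t,t)\ge2\inf_{[t-M,\,t-1]}y .$$
The claim follows by induction on $\lceil t-s\rceil$. ∎

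The next result is a Liouville theorem. It recovers positive semidefiniteness from pointwise positivity.

**Proposition 5.** *Let $I=(-\infty,t_+]$, $s\in I$ and $\ell>0$. Let $B$ be a multiplier that is $k$-expanding at every $t\le s$. Suppose that $B^\ell=B\mathbf 1_{|u-v|>\ell}$ satisfies $\mathcal T_{B^\ell}^j1\le Ae^{-cj}$ for all $j$. Then every symmetric kernel $Y\ge0$ with $Y=\mathcal T_BY$ satisfies $Y\succeq0$.*

*Proof.* In this proof, constants may depend on $k$ and $\ell$. Put $y(t)=Y(t,t)$. By Proposition 4,

$$y(u)\le Ay(u')\qquad(u\le u'\le s). \tag{8}$$

For $\sigma\le s$, let $Z_\sigma=\mathcal G_BE_\sigma$, which is a positive kernel. On $[\sigma,t_+]^2$ we have
$$Y=\mathcal G_BR_\sigma,\qquad R_\sigma=\mathbf 1_{[\sigma,t_+]^2}\,\mathcal T(BY\mathbf 1_{u\wedge v\le\sigma}).$$
The contribution of $P_\sigma$ to $R_\sigma$ is exactly $y(\sigma)E_\sigma$. Therefore $Y\ge y(\sigma)Z_\sigma$.

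We now bound $R_\sigma$ from above. Since $Y$ is bounded,

$$Y=\sum_{j\ge0}\mathcal T_{B^\ell}^j\,\mathcal T\big(BY\mathbf 1_{|u-v|\le\ell}\big). \tag{9}$$

By (3) and (8), $Y\le Ay(\sigma)$ on the part of the strip $|u-v|\le\ell$ that lies in $P_\sigma$. Then (9) extends this bound to $P_\sigma$, and (4) extends it to $P_{\sigma+\ell}$.

Next take $v\le\sigma\le u$. In the region $v\le\sigma$, the strip lies in $P_{\sigma+\ell}$. So the $j$-th term of (9) at $(u,v)$ is at most
$$Ay(\sigma)\min\big(e^{-cj},\ (2g^2)^je^{-(u-\sigma)/2}\big).$$
Summing over $j$ gives $Y(u,v)\le Ay(\sigma)e^{-c(u-\sigma)}$, where we may take $c\le\frac12$. Consequently,
$$R_\sigma\le Ay(\sigma)\,f\otimes f,\qquad f(t)=e^{-c(t-\sigma)}\mathbf 1_{t\ge\sigma}.$$

Write $E_\sigma=e_\sigma\otimes e_\sigma$, so that $f\le A\sum_{j\ge0}e^{-cj}e_{\sigma+j}$. The form $(f,f')\mapsto\mathcal G_B(f\otimes f')(s,s)$ is positive semidefinite. Its triangle inequality and (8) yield
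$$y(s)^{1/2}\le A\sum_{0\le j\le s-\sigma}e^{-cj}p(\sigma+j)^{1/2},\qquad p(\sigma):=y(\sigma)Z_\sigma(s,s)\le y(s).$$

Suppose $y(s)>0$. By dominated convergence, $\limsup_{\sigma\to-\infty}p(\sigma)>0$. The kernels $y(\sigma)Z_\sigma$ are bounded by $Y$ and uniformly Lipschitz on $[\sigma,t_+]^2$. A subsequential limit is therefore a positive kernel $Z\le Y$ with $Z=\mathcal T_BZ$ and $Z(s,s)>0$.

Finally, the positive kernels $Z\le Y$ with $Z=\mathcal T_BZ$ form a compact set for locally uniform convergence. Choose one that maximizes $Z(s,s)$. If $(Y-Z)(s,s)>0$, the preceding argument applied to $Y-Z$ contradicts maximality. So $(Y-Z)(s,s)=0$. Then $Y-Z$ vanishes on $P_s$ by (3), and everywhere by (4). ∎

### 2.2. Weak decorrelation implies uniform decorrelation

For constants $\underline q,\eta_0$ chosen below, consider the conditions

$$q_t\ge\underline q,\qquad C\ge-\eta_0,\qquad C(t,s)\le\eta_0\ \text{ whenever }|t-s|\ge\ell. \tag{10}$$

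**Theorem 6.** *There are positive constants $\underline q,\eta_0,A_1,\gamma_1,k_1,A_*,c_*$, depending only on $(g,\phi,q_0)$, such that every solution satisfying (10) for some $\ell$ has the following properties.*

*(i) $\mathcal T_{a_1}^k1\le A_1e^{-\gamma_1k}$ for all $k$, and $a_1+\Lambda\eta_0\le e^{\gamma_1/2}a_1$.*

*(ii) $C\ge0$ and $q_t\ge2\underline q$.*

*(iii) $\nu_{k_1}^D(t)\ge4e^3$ for all $t\ge t_-+Lk_1$.*

*(iv) $C(t,s)\le A_*e^{-c_*|t-s|}$.*

**Remark.** The point is that the constants do not depend on $\ell$. The last condition in (10) cannot be dropped, since (2) has a positive constant solution when $t_-=-\infty$.

*Proof. Step 1: the choice of $\underline q$.* Consider any solution with $C\ge0$ and $\inf q>0$. Then $C\in\mathcal H$ and $C\ge\mathcal T_{a_1}C$.

Choose $k$ with $(g^k-2)/(Lk)\ge2e^3$. Since $b_1(0)=1$, we can then choose $\rho>0$ with $b_1(e^{2Lk}\rho)^2\ge1/g$. If $q_t<\rho$, then (3) gives $a_1\ge1/g$ on $W$. On the whole line $\mathcal T^k1=g^{2k}$, so (6) gives, for $t\ge t_-+Lk$,
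$$\nu_k^{a_1}(t)\ge g^{-k}\,\frac{g^{2k}-2e^{-k}}{Lk}\ge2e^3 .$$
Apply Proposition 4 with $s=t_-$, or with $s\to-\infty$. We obtain
$$q_t\ge e^{-2(Lk+1)}\min(\rho,q_0/2)=:2\underline q .$$

*Step 2: proof of (i) and (ii).* Assume (10) with $g^2\eta_0\le\underline q/10$. Since $F(C)\ge-\eta_0$, the kernel $C+\mathcal T\eta_0$ belongs to $\mathcal H$. By (3), $C\ge\underline q/4$ where $\chi=1$. Hence
$$F(C)\ge a_1C+\kappa\chi-\eta_0,\qquad\kappa=b(\underline q/4)^3 .$$
For $\eta_0$ small, Proposition 3 gives the first assertion of (i). Decreasing $\eta_0$ further gives the second, because $a_1\ge b$.

The negative part of $C$ satisfies $C^-\le\mathcal TF(C^-)\le e^{\gamma_1/2}\mathcal T_{a_1}C^-$. Iterating and using (i) shows that $C^-=0$. Step 1 then completes (ii).

*Step 3: proof of (iii).* Let $B_1=\sum a_nC^{n-1}$, so that $F(C)=B_1C$. Write $B_1=a_1(1+z)$, where $0\le z\le1/b$. Then $D\ge a_1(1+3z)$.

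For a small $\vartheta>0$, concavity gives $1+z\le(1+3z)^{1-\vartheta}$ on $[0,1/b]$. Thus $B_1\le a_1^\vartheta D^{1-\vartheta}$, and Hölder's inequality gives
$$m_k^{B_1}\le(m_k^{a_1})^\vartheta\,(m_k^D)^{1-\vartheta}.$$
Iterating (2) and using (5), we find $\bar q\,m_k^{B_1}(t)\ge\underline q-q_0e^{-k}$ for $t\ge t_-+Lk$. By (i), $m_k^D(t)\ge ce^{ck}$ for large $k$. Now (6) gives (iii).

*Step 4: a second solution below $C$.* We use a form of the two-replica method of [13]. Fix $s\in I$ and $0<\eta\le\underline q$. We construct a positive kernel $C'\le C$ such that, for some $\theta\in[0,1]$,

$$C'=\theta q_0E_{t_-}+\mathcal TF(C'),\qquad C(s,s)-C'(s,s)=\eta. \tag{11}$$

If $t_-$ is finite, iteration from zero gives an increasing sequence of positive kernels bounded by $C$. Its limit solves the first equation of (11). By (4), the limit is continuous in $\theta$, and it equals $0$ for $\theta=0$ and $C$ for $\theta=1$. We choose $\theta$ by the intermediate value theorem.

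If $t_-=-\infty$, take $\sigma<s$ and iterate from zero the map
$$Y\longmapsto\mathcal T\big(\theta F(C)\mathbf 1_{P_\sigma}+F(Y)\mathbf 1_{P_\sigma^c}\big).$$
The iterates increase and are bounded by $C$. From the first iterate on, they equal $\theta C$ on $P_\sigma$. For such $Y$, the argument of $\mathcal T$ is
$$F(Y)+\mathbf 1_{P_\sigma}\sum_na_n(\theta-\theta^n)C^n,$$
so all the iterates are positive kernels. As before, we choose $\theta$ so that the limit satisfies the second equation of (11). Then we let $\sigma\to-\infty$ along a subsequence, using Arzelà–Ascoli. This gives (11).

In both cases, $\Delta=C-C'\ge0$ belongs to $\mathcal H$ and solves
$$\Delta=(1-\theta)q_0E_{t_-}+\mathcal T_B\Delta,\qquad B=\sum_na_n\sum_{j=0}^{n-1}C^j(C')^{n-1-j}.$$
Here $B$ is a multiplier and $D-\Lambda\Delta\le B\le D$.

Fix $\rho_1>0$ with $\Lambda e^{2Lk_1}\rho_1\le(1-2^{-1/k_1})b$. If $\Delta(t,t)<\rho_1$, then (3) gives $B\ge2^{-1/k_1}D$ on $[t-Lk_1,t]^2$. By (iii), $B$ is then $k_1$-expanding at $t$, provided $t\ge t_-+Lk_1$. With $M=Lk_1+1$, Proposition 4 gives

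$$\Delta(t,t)\ge e^{-2M}\min\big(\rho_1,\ 2^{(t-u)/M-1}\Delta(u,u)\big)\qquad(u\le t). \tag{12}$$

We claim that $\Delta\succeq0$ if $\eta\le\eta_*:=\min(\underline q,\,e^{-2M}\rho_1/4)$. For finite $t_-$ this is clear, since $\Delta=(1-\theta)q_0\,\mathcal G_BE_{t_-}$.

For $t_-=-\infty$, (12) forces $\Delta(u,u)<\rho_1$ for all $u\le s$. So $B$ is $k_1$-expanding at all these times. Where $|u-v|>\ell$, condition (10) gives
$$B\le D\le a_1+\Lambda\eta_0\le e^{\gamma_1/2}a_1 .$$
By (i), Proposition 5 applies and proves the claim.

*Step 5: proof of (iv).* Fix $s<t$. Take $\eta=\eta_*2^{-(t-s)/(2M)}$ and $s'=(s+t)/2$. By (12) and (3), $\Delta\ge c\chi$ on $[s',t]^2$.

The multiplier $B'=\sum a_n(C')^{n-1}$ satisfies $F(C')=B'C'$ and
$$F(C)-B'C\ge a_3C\big(C^2-(C')^2\big)\ge b\Delta^3 .$$
We can therefore apply Proposition 3 on the interval $[s',t]$, with $Y=C$. Iterate (11) $k=\lfloor(t-s')/L\rfloor$ times and use (5). This gives
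$$C'(t,t)\le\bar q\,(Ae^{-ck}+2e^{-k})+q_0e^{-k}\le Ae^{-c(t-s)} .$$
Both $\Delta$ and $C'$ are positive semidefinite, so
$$C(t,s)=\Delta(t,s)+C'(t,s)\le\sqrt{\bar q\,\eta}+\sqrt{\bar q\,C'(t,t)}\le A_*e^{-c_*(t-s)}.$$
The number $\ell$ was used only to show that $\Delta\succeq0$, so it does not enter these constants. ∎

### 2.3. Approximate solutions

**Corollary 7.** *For each $\varepsilon>0$ there is $\delta_0>0$ such that the following holds for every $T>0$. Let $C\succeq0$ be a kernel on $[0,T]^2$, bounded by $\bar q$ and $(1+3g)\bar q$-Lipschitz in each variable. Suppose that*
$$|C-q_0E_0-\mathcal TF(C)|\le\delta_0 .$$
*Then $q_t\ge\underline q$ and $-\varepsilon\le C(t,s)\le A_*e^{-c_*|t-s|}+\varepsilon$. Moreover, $D$ is $k_1$-expanding at every $t\in[Lk_1,T]$.*

*Proof.* It suffices to prove the conclusions, for large $n$, along any sequence $(C^n,T_n)$ whose defects tend to zero. Fix $\ell>1$ with $A_*e^{-c_*(\ell-1)}\le\eta_0/2$. Let $S_n\le T_n$ be maximal such that (10) holds on $[0,S_n]^2$. This is well defined for large $n$, because $C^n(0,0)\to q_0\ge2\underline q$.

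Take any $s_n\le t_n\le S_n$. Along a subsequence, the translates $C^n(t_n+\cdot,t_n+\cdot)$ converge to a solution on $[-\lim t_n,0]$, an interval that may be unbounded. This solution satisfies (10), so Theorem 6 applies to it. Hence $\liminf C^n(t_n,t_n)\ge2\underline q$. If $t_n-s_n\to\tau<\infty$, every limit point of $C^n(t_n,s_n)$ lies in $[0,A_*e^{-c_*\tau}]$.

Suppose instead that $t_n-s_n\to\infty$. Extract a further subsequence so that the translates at $s_n$ also converge to a solution, and so that
$$\Gamma(u,v)=\lim C^n(t_n+u,s_n+v),\qquad u,v\le0,$$
exists. Let $q^{(1)},q^{(2)}$ be the diagonals of the two limit solutions. By (10), $|\Gamma|\le\eta_0$. The limit equation and the choice of $\eta_0$ give
$$|\Gamma|\le e^{\gamma_1/2}\,\mathcal T\big(b_1(q^{(1)})\otimes b_1(q^{(2)})\,|\Gamma|\big).$$
The operator on the right factorizes as $\mathcal L_1\otimes\mathcal L_2$, where
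$$\mathcal L_if(t)=g\int_{-\infty}^te^{-(t-u)}b_1(q^{(i)}_u)f(u)\,du .$$
Theorem 6(i) says that $(\mathcal L_i^k1)^2\le A_1e^{-\gamma_1k}$. Iteration gives $\Gamma=0$, so $C^n(t_n,s_n)\to0$.

Thus, uniformly on $[0,S_n]^2$,
$$C^n(t,t)\ge2\underline q-o(1),\qquad-o(1)\le C^n(t,s)\le A_*e^{-c_*|t-s|}+o(1).$$
These bounds improve (10) strictly, so $S_n=T_n$ for large $n$ by continuity. The last assertion follows from Theorem 6(iii) by the same compactness argument, since $\nu_{k_1}^D(t)$ depends continuously on $C$ in a window of fixed size. ∎

## 3. Coupling and propagation of chaos

Let $T\ge\log N$. For use in Section 4, we include $r\ge0$ tangent directions $\zeta^1,\dots,\zeta^r$. These are independent standard Gaussian vectors in $\mathbb R^N$, independent of $(J,\xi)$. We assume $(r+1)T^2\sqrt N\log N=o(N)$.

**Proposition 8.** *There are an integer $m\le A(r+1)T^2\sqrt N$ and random vectors $v_1,\dots,v_m$, orthonormal for $\langle\cdot,\cdot\rangle$, such that the matrix*
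$$G=\big[\,\xi/\sqrt{q_0},\ \zeta^1,\dots,\zeta^r,\ Jv_1,\dots,Jv_m\,\big]$$
*has independent standard Gaussian entries. Let $V=\operatorname{span}(v_j)$. With probability tending to one, for all $t\le T$ and all $y_0\in\operatorname{span}(\zeta^l)$,*
$$\operatorname{dist}(x_t,\operatorname{ran}G)+\operatorname{dist}(\phi(x_t),V)\le N^{-2},$$
$$\operatorname{dist}(y_t,\operatorname{ran}G)+\operatorname{dist}(\phi'(x_t)y_t,V)\le N^{-2}|y_t| .$$

*Proof.* Work on $\Omega_N$, and take $x^0\in\mathbb R^N$ with $|x^0|\le2\sqrt{\bar q}$. In the complex ball $|x-x^0|\le h_0/(2\sqrt N)$, every coordinate has imaginary part at most $h_0/2$. There the vector field of (1) is holomorphic, and it is bounded and Lipschitz uniformly in $N$.

The solution starting from $x^0$ is therefore holomorphic for complex times of modulus at most $2h$, where $h=c/\sqrt N$. The same holds for the tangent solutions. By Cauchy's estimates, on $[0,h]$ the functions $x$ and $\phi(x)$ are within $A2^{-p}$ of their Taylor polynomials of degree $p$. For $y$ and $\phi'(x)y$ the error is at most $A2^{-p}|y_0|$.

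Replace the flow by this Taylor polynomial on $\lceil T/h\rceil$ successive steps, both for $x$ and for the tangent vectors issued from the $\zeta^l$. An error made in one step is later amplified by at most $A\sqrt Ne^{AT}$. The factor $\sqrt N$ comes from the bound
$$|(\phi'(x)-\phi'(x'))y|\le A\sqrt N\,|x-x'|\,|y| .$$
Taking $p=\lceil A'T\rceil$ with $A'$ large makes all errors at most $N^{-3}e^{-(1+3g)T}$.

For $y_0=\sum\lambda_l\zeta^l$ we have $|y_t|\ge e^{-(1+3g)T}|y_0|$. With probability tending to one we also have $\sum|\lambda_l|\le2\sqrt r\,|y_0|$, uniformly in $\lambda$. So the error on $y$ is small relative to $|y_t|$, as required.

The Taylor coefficients obey
$$(j+1)x^{[j+1]}=-x^{[j]}+gJ\varphi^{[j]},$$
where the coefficient $\varphi^{[j]}$ of $\phi(x)$ is a function of $x^{[0]},\dots,x^{[j]}$. The tangent coefficients obey a recursion of the same form. The scheme, which is defined for every $J$, thus uses $J$ only through
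$$m=(r+1)(p+1)\lceil T/h\rceil$$
matrix-vector products. Each vector to be multiplied is determined by $\xi$, the $\zeta^l$ and the earlier products.

Orthonormalize these vectors successively to obtain $v_1,\dots,v_m$. When a vector is already in the span of the earlier ones, choose any new unit direction as a measurable function of the past. Given the past, the restriction of $J$ to the orthogonal complement of $v_1,\dots,v_{j-1}$ keeps its original Gaussian law. Hence $Jv_j$ is standard Gaussian and independent of the past.

By construction, the Taylor polynomials of $x$ and $y$ take values in $\operatorname{ran}G$. Those of $\phi(x)$ and $\phi'(x)y$ take values in $V$. ∎

Let $d=1+r+m$, let $G_i\in\mathbb R^d$ be the $i$-th row of $G$, and put
$$\delta=\sqrt{d\log N/N}.$$
The families $(w\cdot G_i)_{w\in\mathbb R^d}$ are independent for different neurons. Proposition 8 gives a label $w_t$ such that $|x^i_t-w_t\cdot G_i|\le N^{-3/2}$ for all $i$.

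**Proposition 9.** *Fix $R>0$ and $H\in C^1(\mathbb R^n)$ with $|H(z)|+\|\nabla H(z)\|\le A(1+\|z\|^2)$. With probability tending to one,*
$$\sup_{\|w_1\|,\dots,\|w_n\|\le R}\Big|\frac1N\sum_iH(w_1\cdot G_i,\dots,w_n\cdot G_i)-\mathbb E\,H(w_1\cdot G_1,\dots,w_n\cdot G_1)\Big|\le A_{H,R}\,\delta .$$

*Proof.* For fixed labels, the summands are independent and uniformly subexponential. By Bernstein's inequality [16], a deviation larger than $A'\delta$ has probability at most $2\exp(-cA'^2d\log N)$. For large $A'$, this allows a union bound over an $N^{-3}$-net, which has at most $(AN^3)^{nd}$ points.

With probability tending to one, $\max_i\|G_i\|\le2\sqrt N$. The summands are then $AN^{3/2}$-Lipschitz in the labels, so the error between net points is negligible. ∎

Taking $H=z_1z_2$ gives

$$|\langle Gw,Gw'\rangle-w\cdot w'|\le A\delta\|w\|\|w'\| . \tag{13}$$

So $J$ preserves inner products on $V$ up to a relative error $A\delta$. Likewise, $JV$ is orthogonal to $\xi$ and to $\operatorname{span}(\zeta^l)$ up to a relative error $A\delta$.

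*Proof of Theorem 1.* We may assume $\alpha>0$. Take $r=0$ and $T=N^\alpha$, so that $\delta\le AN^{\alpha-1/4}\sqrt{\log N}\to0$.

By (13), the labels $w_t$ are bounded and $w_t\cdot w_s=C^N(t,s)+O(\delta)$. By Gaussian interpolation, the Gaussian integral of a function with bounded second derivatives is Lipschitz in the covariance. Proposition 9 therefore gives the second assertion of (i). In particular,
$$\langle\phi(x_u),\phi(x_v)\rangle=F(C^N)(u,v)+O(\delta).$$

Now take inner products in the identity
$$x_t=e^{-t}\xi+g\int_0^te^{-(t-u)}J\phi(x_u)\,du .$$
Proposition 8 and (13) give
$$C^N=q_0E_0+\mathcal TF(C^N)+O(\delta)$$
uniformly on $[0,T]^2$. This proves (i).

On $\Omega_N$ we have $|\dot x_t|\le(1+3g)\sqrt{\bar q}$, so $C^N$ satisfies the hypotheses of Corollary 7 for large $N$. This proves (ii). ∎

## 4. Lyapunov exponents of the finite network

*Proof of Theorem 2.* Since $4\alpha<1/2-6\alpha$, we may increase $\beta$ and assume $\beta>4\alpha$. Take
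$$T=N^\alpha,\qquad r=\lceil2N^\beta\rceil,\qquad\delta_1=T^{-1}N^{-\epsilon},\qquad\text{where }0<2\epsilon<\beta-4\alpha .$$
With $\delta'=\delta+\delta_1^2$, we have

$$\delta'T^2\le AN^{3\alpha+\beta/2-1/4}\sqrt{\log N}+N^{-2\epsilon}\longrightarrow0. \tag{14}$$

As in Section 3, Corollary 7 applies to $C^N$. Let $D$ be the multiplier associated with $C^N$.

*Choice of the subspace.* Let $\mathcal V$ be the set of $y_0\in\operatorname{span}(\zeta^l)$ such that $\langle y_u,x_v\rangle=0$ for all $u,v\in\delta_1\mathbb Z\cap[0,T]$. These are $O(N^{4\alpha+2\epsilon})$ linear conditions, so $\dim\mathcal V\ge N^\beta$ for large $N$.

Fix $y_0\in\mathcal V$ with $|y_0|=1$, and put
$$K(t,s)=\langle y_t,y_s\rangle,\qquad z_t=|y_t| .$$
Since $|\dot y_t|\le(1+3g)z_t$, we have $|\langle y_u,x_v\rangle|\le A\delta_1z_u$ for all $u,v\le T$. All the estimates below are uniform in $y_0$.

*The equation for $K$.* Let $(X,X',Y,Y')$ be centered Gaussian, with $Y$ and $Y'$ of bounded variance. Suppose the covariances between $(X,X')$ and $(Y,Y')$ are $O(\epsilon')$. Two Gaussian integrations by parts give
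$$\mathbb E[\phi'(X)\phi'(X')YY']=\mathbb E[\phi'(X)\phi'(X')]\,\mathbb E[YY']+O(\epsilon'^2).$$
Apply Proposition 9 to the labels of $x_u$, $x_v$, $y_u/z_u$ and $y_v/z_v$, and use this identity with $\epsilon'=\delta+\delta_1$. We obtain
$$\langle\phi'(x_u)y_u,\ \phi'(x_v)y_v\rangle=D(u,v)K(u,v)+O(\delta')\,z_uz_v .$$
Duhamel's formula, Proposition 8 and (13) then give

$$|K-E_0-\mathcal T_DK|\le A\delta'\,\hat z\otimes\hat z,\qquad\hat z_t=e^{-t}+g\int_0^te^{-(t-u)}z_u\,du. \tag{15}$$

*Comparison with the exact linear solution.* Let $\bar K=\mathcal G_DE_0$, which belongs to $\mathcal H$. We have $\hat z\otimes\hat z\preceq2E_0+2\mathcal T(z\otimes z)$, and $\mathcal G_D$ preserves both orders. So (15) implies

$$|K-\bar K|(t,t)\le A\delta'\big(\bar K+\mathcal G_D\mathcal T(z\otimes z)\big)(t,t). \tag{16}$$

Suppose that $K(u,u)\le2\bar K(u,u)$ for all $u\le t$. Cut $[0,t]$ at the integers into intervals $I_j$. On $[0,t]^2$,
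$$z\otimes z\preceq(T+1)\sum_j(z\otimes z)\mathbf 1_{I_j^2}.$$
For $u,v\in I_j$, inequality (3) and $D\ge b$ give
$$z_uz_v\le AK(j,j)\le A\bar K(j,j)\le A\,D(u,v)\bar K(u,v).$$
Therefore
$$\mathcal G_D\mathcal T(z\otimes z)(t,t)\le AT\,\mathcal G_D\mathcal T_D\bar K(t,t)=AT\sum_kk\,\mathcal T_D^kE_0(t,t).$$

The numbers $p_k=\mathcal T_D^kE_0(t,t)/\bar K(t,t)$ form a probability distribution. Moreover, $\mathcal T_D^kE_0(t,t)\le e^{-2t}(gt)^{2k}/(k!)^2$ and $\bar K(t,t)\ge e^{-2t}$. By Jensen's inequality,
$$\sum_kkp_k\le\log\sum_ke^kp_k\le AT .$$
Combining this with (14) and (16), we get, for large $N$,
$$|K-\bar K|(t,t)\le A\delta'T^2\,\bar K(t,t)\le\tfrac12\bar K(t,t).$$
By continuity, this bound holds for all $t\le T$.

Finally, $D$ is $k_1$-expanding on $[Lk_1,T]$ by Corollary 7. Proposition 4 with $\rho=\infty$ gives
$$\bar K(t,t)\ge c\,e^{2\gamma(t-s)}\bar K(s,s),\qquad2\gamma=\frac{\log2}{Lk_1+1}.$$
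The same bound, with a smaller $c$, follows for $K(t,t)=|y_t|^2$. ∎

## 5. Discussion

We have shown that the chaos predicted in [13] persists in the finite noiseless network far beyond the time at which individual trajectories cease to be predictable. Two ingredients make this possible. The Gaussian coupling is exact and uniform in its label, so the mean-field equation holds with an error that does not grow exponentially. Theorem 6 then prevents this error from accumulating into a loss of mixing.

The results also bear on the selection of the stationary state. Consider a limit of time translates of $C^N$, taken at times that diverge but remain below $N^\alpha$. It solves (2) with $t_-=-\infty$. If it is stationary, say equal to $\mathsf c(t-s)$, then
$$\ddot{\mathsf c}=\mathsf c-g^2F(\mathsf c),$$
with both variances equal to $\mathsf c(0)$. Theorem 1 forces $\mathsf c(0)>0$ and $\mathsf c(\tau)\to0$ as $\tau\to\infty$. So $\mathsf c$ is a homoclinic orbit of this equation, as proposed in [13], and the constant and periodic solutions are excluded. Whether every such limit is stationary remains open. For this reason we obtain a positive lower bound on the Lyapunov exponent and not its predicted value.

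The exponents $1/4$ and $1/20$ come from crude estimates, such as the step size $N^{-1/2}$ in Proposition 8, and we do not expect them to be optimal. The method must stop once the trajectory has explored of order $N$ directions of $J$. Longer times, and in particular the limit $t\to\infty$ at fixed $N$, would require randomness drawn from the initial condition. It also remains to prove that a positive fraction of the Lyapunov exponents is positive, as the analysis of [7] indicates.
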